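# A strong characterization of the Airy$_\beta$ line ensemble via the classification of pole evolutions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Huang and Zhang characterized the Airy$_\beta$ line ensemble by a stochastic Burgers equation for its Stieltjes transform, together with quantitative Airy asymptotics. For every $\beta>0$, we classify all solutions of this equation that exist for all real times, with no further hypothesis. They are mixtures of Sine$_\beta$ dynamics and of a family indexed by an explicit class of meromorphic functions. It follows that a solution is an affine shift of the Airy$_\beta$ line ensemble if and only if its top pole is $o(t^2)$ along a sequence $t\to-\infty$. We also find all stationary solutions, prove that the initial value problem is well posed, and deduce the conjecture of Bourgade and Huang that loop equations characterize Airy$_\beta$ and Sine$_\beta$ for all $\beta>0$.

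## 1. Introduction

A universal limit is easiest to identify when it can be recognized from a short list of properties, as Brownian motion can through Lévy's theorem. At the edge of one-dimensional log-gases, the expected space-time limit is the Airy$_\beta$ line ensemble (ALE$_\beta$). This is the stationary family of curves $\mathcal A_1(t)\ge\mathcal A_2(t)\ge\cdots$ obtained as the edge limit of Dyson Brownian motion (DBM) [La, GXZ, HZ]. Its Stieltjes transform solves a closed stochastic equation. In this paper we determine exactly what that equation alone implies.

### 1.1. Background

Fix $\beta>0$ and put $\kappa=\frac{2-\beta}{2\beta}$. Let $\mathcal N$ be the space of Nevanlinna functions, that is, holomorphic maps $F:\mathbb H\to\mathbb H\cup\mathbb R$, with the locally uniform topology. We set $F(\bar w)=\overline{F(w)}$ and write $F[w,w']=\frac{F(w)-F(w')}{w-w'}$. Each $F\in\mathcal N$ has a representation
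$$F(w)=b+\mathfrak c(F)w+\int\Big(\frac1{x-w}-\frac x{1+x^2}\Big)d\mu_F(x),\qquad b\in\mathbb R,\quad \mathfrak c(F)\ge0 .$$
Let $\mathcal N_p$ consist of the *particle-generated* $F$, for which $\mu_F$ is a configuration (a locally finite sum of unit masses). The equation is
$$dY_t=dM_t+\big(\kappa Y_t''+Y_tY_t'-\tfrac12\big)dt,\qquad d\langle M(w),M(w')\rangle_t=\tfrac2\beta\,\partial_w\partial_{w'}Y_t[w,w']\,dt. \tag{1.1}$$

**Definition 1.1.** A *solution* on a time interval is a continuous adapted $\mathcal N$-valued process satisfying (1.1) for all $w,w'\in\mathbb C\setminus\mathbb R$, where the increments of each $M(w)$ from any fixed time are local martingales.

Let $\mathfrak a_j$ be the zeros of the Airy function, and set
$$Y^{\rm Ai}_t(w)=\sum_j\Big(\frac1{\mathcal A_j(t)-w}-\frac1{\mathfrak a_j}\Big)-\frac{\mathrm{Ai}'(0)}{\mathrm{Ai}(0)}.$$
Huang and Zhang showed that $Y^{\rm Ai}$ is a solution with the following property [HZ, Proposition 7.6 and Corollary 3.2]. For some $\mathfrak d>0$, some $t_j\to-\infty$ and some tight family $C_j$, the poles of $Y_{t_j}$ are at most $C_j$, and
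$$|Y_{t_j}(w)-\sqrt w|\le \frac{C_j(\operatorname{Im}\sqrt w)^{1-\mathfrak d}}{\operatorname{Im}w}\quad\text{whenever }\operatorname{Im}w\ge C_j\sqrt{1+(\operatorname{Re}w\vee0)}. \tag{1.2}$$
Their main result [HZ, Theorem 1.15] is that every $\mathcal N_p$-valued solution on $\mathbb R$ with this property has the law of $Y^{\rm Ai}$. The recent universality results of Huang, Xu and Xu [HXX] use it in this form.

Three related questions have been studied.

- For $\beta=2$, Aggarwal and Huang [AH] identified Brownian Gibbs ensembles, up to an affine shift, from the parabolic asymptotics of the top curve alone.
- Bourgade and Huang [BH] characterized the Airy$_\beta$ and Sine$_\beta$ point processes by loop equations for rational $\beta$. They conjectured the same for all $\beta>0$.
- Infinite DBM has been constructed for restricted classes of initial data [Ts, OT, AL1]. Assiotis and Li [AL1, §1.4] asked for an intrinsic class in which the Stieltjes transform equation has unique solutions. They proved uniqueness for three other function-valued evolutions by duality [AL2].

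### 1.2. Main characterization result

Let $x_1(t)=\sup\operatorname{supp}\mu_{Y_t}\in[-\infty,\infty]$. Consider two conditions, with limits in probability along deterministic sequences.

- **(T)** $x_1(t_j)/t_j^2\to0$ for some $t_j\to-\infty$.
- **(N)** $\sqrt{y_k}\,\big(Y_t(iy_k)-\sqrt{iy_k}\big)\to0$ for one time $t$ and some $y_k\to\infty$.

**Theorem 1.2.** *Let $Y$ be a solution of (1.1) on $\mathbb R$.*

1. *Condition (T) holds if and only if $Y$ has the law of $Y^{\rm Ai}_t(w-\alpha t-\delta)-\alpha$, with $(\alpha,\delta)\in\mathbb R^2$ random and independent of $Y^{\rm Ai}$. The poles are then $\mathcal A_j(t)+\alpha t+\delta$.*
2. *$Y$ has the law of $Y^{\rm Ai}$ if and only if (T) and (N) hold.*
3. *The laws of stationary solutions are in bijection with the probability measures on $\mathcal N_p$ that are invariant under real translations of the argument. A stationary solution with $x_1(0)<\infty$ almost surely is ALE$_\beta$ shifted by an independent constant.*

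This is deduced from a description of all solutions. The change of frame $Z_t(w)=Y_t(w+t^2/4)+t/2$ subtracts $t^2/4$ from each pole. It turns (1.1) into
$$dZ_t=dM_t+(\kappa Z_t''+Z_tZ_t')\,dt,\qquad d\langle M(w),M(w')\rangle_t=\tfrac2\beta\,\partial_w\partial_{w'}Z_t[w,w']\,dt. \tag{1.3}$$
Let $\mathcal D$ be the set of functions
$$\Phi(z)=a_0+a_1z+(1+z^2)F(z),\qquad a_0,a_1\in\mathbb R,\quad F\in\mathcal N, \tag{1.4}$$
such that $(1+x^2)\mu_F(dx)$ is a configuration and $\inf_{\mathbb H}\operatorname{Im}\Phi(z)/\operatorname{Im}z=-\infty$. We call this configuration the poles of $\Phi$.

**Theorem 1.3.** *There are laws $\mathbf P_d$, indexed by $d\in\mathcal D\sqcup(\mathbb H\cup\mathbb R)$, such that the laws of solutions of (1.3) on $\mathbb R$ are exactly the mixtures $\int\mathbf P_d\,\nu(\mathrm dd)$. The probability measure $\nu$ is unique. Moreover:*

1. *Under $\mathbf P_\Phi$ with $\Phi\in\mathcal D$, we have $T(Z_{-T}(Tz)-z)\to\Phi(z)$ as $T\to\infty$, locally uniformly in probability.*
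2. *Under $\mathbf P_v$ with $v\in\mathbb H\cup\mathbb R$, the process is stationary and $Z_t(iy)\to v$ in probability as $y\to\infty$. If $v\in\mathbb H$, the poles of $Z_t$ form Sine$_\beta$ with intensity $\operatorname{Im}v/\pi$. If $v\in\mathbb R$, then $Z\equiv v$.*
3. *$Y^{\rm Ai}$ corresponds to $\Phi(z)=-z^2$.*

We make three comments.

*(i) Comparison with [HZ].* The hypothesis of [HZ] makes $x_1(t_j)$ tight [HZ, Corollary 2.4], which gives (T). Also, (1.2) at a single time gives (N). So Theorem 1.2 contains their characterization.

*(ii) Sharpness.* Brownian rescaling in (1.3) gives solutions for which $x_1(t)/t^2$ tends to an arbitrarily small nonzero constant. A constant shift makes the quantity in (N) of order one. Stationarity alone does not force a shift of ALE$_\beta$: in Theorem 1.2(3), take the law of $-\pi\cot\pi(z+U)$ with $U$ uniform on $[0,1]$.

*(iii) Other members of the family.* The data $-z^2+\sum_j(a_j-z)^{-1}$ and $z^3$ are natural general-$\beta$ versions of Airy ensembles with wanderers [AFM, Di] and of the Pearcey process. We do not prove these identifications at $\beta=2$.

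### 1.3. Well-posedness and convergence

**Theorem 1.4.** *Let $F\in\mathcal N$ and $\tau>0$. Equation (1.3) has a solution on $[0,\tau]$ with $Z_0=F$ if and only if $F\in\mathcal N_p$ and $\tau\mathfrak c(F)<1$. The solution is unique in law and Markov, and its law depends continuously on $F$.*

For $\tau\mathfrak c(F)<1$, let $G=S_\tau F\in\mathcal N$ solve $G(w)=F(w+\tau G(w))$. This is the deterministic Burgers flow, or free convolution with a semicircle law [Bi].

**Theorem 1.5.** *Let $T_n\to\infty$, and let $Z^n$ solve (1.3) with $Z^n_{-T_n}=F_n\in\mathcal N_p$. Suppose that $S_{T_n}F_n\to G$ and $\mathfrak c(G)=0$. Then $Z^n$ converges in law to $\mathbf P_d$, locally uniformly in $(t,w)$. Here $d=v$ if $G\equiv v$. Otherwise $d=\Phi$ is determined by $\Phi(G(w))=-w$.*

Thus the local limit of DBM from arbitrary initial data can be read off from the free convolution, at edges, at cusps and in the bulk. The topology is local, so it does not detect outliers escaping to infinity.

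### 1.4. Loop equations

**Corollary 1.6.** *Let $V(w)=w$ or $V(w)=-1$. Let $s$ be a random element of $\mathcal N_p$ such that $s(i)$ has all moments. Suppose that, for all non-real $w,w_1,\dots,w_k$ and every polynomial $Q$ in $s(w_1),\dots,s(w_k)$,*
$$\mathbb E\Big[\big(2\kappa s'(w)+s(w)^2-V(w)\big)Q+\frac2\beta\sum_j\partial_{w_j}s[w,w_j]\,\partial_jQ\Big]=0. \tag{1.5}$$
*If $V(w)=w$, then $s$ has the law of $Y_0^{\rm Ai}$. If $V=-1$, then $s$ has the law of $Z_0$ under $\mathbf P_i$.*

This proves the conjecture of [BH]. Its bulk half is closely related to uniqueness for the DLR equations of Sine$_\beta$, which is the subject of [As], and we claim no priority for that half.

### 1.5. Proof ideas

**Rigidity.** Section 3 shows that $Z_t-S_{t-s}Z_s$ is $O(1/\operatorname{Im}w)$ with Gaussian tails, uniformly in $Z_s$ and $t-s$. We work along characteristics, as in [HL, AdH, Bo, HZ]. Uniformity holds because the noise and the damping along a characteristic have the same rate. An equilibrium estimate of this strength is due to Bourgade, Mody and Pain [BMP].

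**Uniqueness from asymptotic expansions.** If $w=i\eta$ sees $N$ particles, iterating Itô's formula determines the moments of $Z_t$ near $w$ up to an error $e^{-cN^{4/5}}$. When the deterministic profile is not constant, $N\gtrsim\eta^{4/3}$ along a sequence. The error is then superexponential in $\eta$, and analyticity forces it to vanish. This is the mechanism of Watson's uniqueness theorem for asymptotic series.

**Coupling.** For a constant profile, $N\asymp\eta$ is too small. We then run two solutions independently until their phases agree, and afterwards drive them by the same noise. The second stage builds on the coupling method of [BEYY, LSY] and on Bourgade's observable [Bo].

The class (1.4) is an analogue of the class in Newman's theorem on Fourier transforms with only real zeros [Ne]. The fact that solutions must consist of particles parallels a result for the Dean–Kawasaki equation [KLR].

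**Notations.** The constants $C,c>0$ may change from line to line. In Section 3 they depend only on $\beta$. We write $B(w,r)$ for a closed disc. In Sections 2–6, "solution" refers to (1.3). After stopping on exit from a compact subset of $\mathcal N$, Cauchy's formula lets us differentiate (1.3) in $w$ and evaluate it along smooth deterministic curves.

## 2. Preliminaries

### 2.1. Estimates on Nevanlinna functions

For $F\in\mathcal N$, the integral representation and Cauchy–Schwarz give
$$|F[w,w']|^2\le\frac{\operatorname{Im}F(w)}{\operatorname{Im}w}\cdot\frac{\operatorname{Im}F(w')}{\operatorname{Im}w'},\qquad \mathfrak c(F)=\inf_{w}\frac{\operatorname{Im}F(w)}{\operatorname{Im}w}=\lim_{y\to\infty}\frac{F(iy)}{iy}. \tag{2.1}$$
Since $y\operatorname{Im}F(x+iy)$ is nondecreasing in $y$, integrating the bound on $F'$ gives
$$|F(x+iy)-F(x+iy')|\le y'\operatorname{Im}F(x+iy')/y,\qquad y\le y'. \tag{2.2}$$
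Write $y=\operatorname{Im}w$ and $a=(x-w)^{-1}$, and set $\Lambda_F=\operatorname{Im}F/y-F'$. Using $a-\bar a=2iy|a|^2$, we get
$$q_F:=\operatorname{Re}\Lambda_F=2y^2\!\int|a|^4d\mu_F,\qquad |yF''-i\Lambda_F|=\Big|4y^2\!\int a^2|a|^2d\mu_F\Big|\le2q_F. \tag{2.3}$$

By Schwarz–Pick, $|F(z)-F(w)|\le C_R\operatorname{Im}F(w)$ when $z$ and $w$ are within hyperbolic distance $R$. In particular, the sets $\{|F(i)|\le R\}$ are compact. Convergence in $\mathcal N$ implies vague convergence of the measures, so $\mathcal N_p$ is closed.

Finite sums $\sum_j(x_j-w)^{-1}$ are dense in $\mathcal N_p$. Indeed, one truncates the measure, approximates a real constant by many atoms at one distant point, and approximates $\mathfrak cw$ by many atoms at two distant opposite points.

By [CL], for every $\beta>0$ and all weakly ordered initial data, the finite DBM
$$dx_j=\sqrt{2/\beta}\,dB_j+\sum_{k\ne j}\frac{dt}{x_j-x_k}$$
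has a unique ordered strong solution, and each interaction term is locally integrable in time. By Itô's formula, $\sum_j(x_j(t)-w)^{-1}$ is a solution of (1.3).

Finally, for $\gamma>0$ and $\alpha,\delta\in\mathbb R$, the following maps preserve solutions:
$$Z\mapsto\gamma Z_{\gamma^2t}(\gamma w),\qquad Z\mapsto Z_t(w-\alpha t-\delta)-\alpha. \tag{2.4}$$

### 2.2. Characteristic flow

Fix $w\in\mathbb H$. If $\omega-\tau F(\omega)=w$ has a root $\omega\in\mathbb H$, then $\tau\operatorname{Im}F(\omega)<\operatorname{Im}\omega$. By (2.1), the root is simple and $\tau\mathfrak c(F)<1$.

Conversely, suppose $\tau\mathfrak c(F)<1$. The Denjoy–Wolff point of $z\mapsto w+\tau F(z)$ can be neither real nor infinite, so there is exactly one root. We have $S_\tau F(w)=F(\omega)$. By Hurwitz's theorem, $S_\tau F$ is continuous in $(\tau,F)$.

Let $G_r=S_{r-s}F$ for $r\in[s,t]$. For $r\le u$, the map
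$$\omega_{r,u}(z)=z+(u-r)G_u(z)$$
sends $\mathbb H$ to itself and satisfies $G_r\circ\omega_{r,u}=G_u$. It has a left inverse, so it is univalent.

Put $K=G_u[z,z']$ and $\tau=u-r$. Then $K=(1+\tau K)\,G_r[\omega_{r,u}(z),\omega_{r,u}(z')]$, and the last factor has modulus at most $1/\tau$ by (2.1). Hence $\tau|K|\le|1+\tau K|$, and
$$|1+\tau K|\ge\tfrac12\vee\tfrac13(1+\tau|K|),\qquad z,z'\in\mathbb C\setminus\mathbb R. \tag{2.5}$$

### 2.3. Data at time $-\infty$

**Lemma 2.1.** *Let $T_n\to\infty$ and $F_n\in\mathcal N_p$. Put $\Phi_n(z)=T_n(F_n(T_nz)-z)$ and $G^n_t=S_{T_n+t}F_n$.*

(a) *Suppose $G_0^n\to G$ and $\mathfrak c(G)=0$. Then, for every $t$, $G^n_t$ is defined for large $n$ and has a limit $G_t$. If $G\equiv v$, then $G_t\equiv v$. Otherwise $\Phi_n\to\Phi\in\mathcal D$, and $\Phi(G(w))=-w$.*

(b) *Suppose $\Phi_n\to\Phi\in\mathcal D$, and put $H_t(z)=-\Phi(z)-tz$. Then the hypothesis of (a) holds with a nonconstant $G$, and*
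$$G_t(H_t(z))=z\ \text{ if }H_t(z)\in\mathbb H,\qquad H_t(G_t(w))=w,\qquad \liminf_{\eta\to\infty}\eta^{-1/3}|G_t(i\eta)|>0. \tag{2.6}$$

(c) *Every $\Phi\in\mathcal D$ arises as in (b).*

*Proof.* For $F\in\mathcal N$ we have
$$\frac{F(z)-\operatorname{Re}F(i)-z\operatorname{Im}F(i)}{1+z^2}=\int\frac{d\mu_F(x)}{(1+x^2)(x-z)}\in\mathcal N.$$
Each $\Phi_n$ is an element of $\mathcal N_p$ minus $T_nz$. So it has the form (1.4) with a configuration of poles, and this form passes to locally uniform limits. Centering the identity at another point gives the following fact.

$(*)$ If the $\Phi_n$ are bounded at two points that stay separated in a compact subset of $\mathbb H$, then they are locally bounded.

(a) Since $\mathfrak c(G)=0$, the map $w-tG(w)$ is nonconstant and sends some disc compactly into $\mathbb H$. By Section 2.2, $G^n_t$ is defined for large $n$, and $G_t^n(w-tG^n_0(w))=G_0^n(w)$ on that disc. Compactness and the identity theorem give the limit $G_t$.

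Suppose $G$ is nonconstant. The identity $\Phi_n(G_0^n(w)+w/T_n)=-w$ and $(*)$ give $\Phi_n\to\Phi$ with $\Phi(G(w))=-w$. At $z=G(i\eta)$ we have $\operatorname{Im}\Phi(z)/\operatorname{Im}z=-\eta/\operatorname{Im}G(i\eta)\to-\infty$. Hence $\Phi\in\mathcal D$.

(b) Whenever the argument on the left is in $\mathbb H$, the function $G^n_t$ is defined and
$$G_t^n\big(-tz-(1+t/T_n)\Phi_n(z)\big)=z+\Phi_n(z)/T_n.$$
Since $\Phi\in\mathcal D$, the function $H_t$ is nonconstant and takes some value in $\mathbb H$. This gives the convergence of $G^n_t$ and the two identities. It also gives $\mathfrak c(G_0)=0$ by (2.1).

The function $F$ in (1.4) satisfies $|F(z)|\le C(1+|z|^2)/y$ at $z=x+iy$. Therefore
$$\operatorname{Im}[(1+z^2)F(z)]\ge-(y^2+2|x|y)|F(z)|\ge-C(1+|z|)^3.$$
It follows that $\eta=\operatorname{Im}H_t(G_t(i\eta))\le C(1+|G_t(i\eta)|)^3$.

(c) As in Section 2.1, approximate $F$ in (1.4) by finite sums $\sum_j(1+x_j^2)^{-1}(x_j-z)^{-1}$. The resulting $\Phi_n$ equals $\sum_j(x_j-z)^{-1}$ plus a real affine function. Choose $T_n\ge n$ so large that $\Phi_n(z)+T_nz\in\mathcal N_p$, and put $F_n(w)=(\Phi_n(w/T_n)+w)/T_n$. ∎

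### 2.4. Solutions consist of particles

**Lemma 2.2.** *A solution on an interval of positive length almost surely stays in $\mathcal N_p$.*

*Proof.* Fix a real $f\in C_c(\mathbb R)$, and put $I_y(F)=y^3\int f(x)|F(x+iy)|^2dx$. The drift of $I_y(Z_t)$ is $D_y(Z_t)$, where
$$D_y(F)=y^3\!\int f(x)\Big[2\operatorname{Re}\big(\bar F(\kappa F''+FF')\big)+\frac{q_F}{\beta y^2}\Big](x+iy)\,dx .$$
Near $\operatorname{supp}f$, the function $F$ is a bounded holomorphic function plus the Stieltjes transform $R$ of a finite measure $\mu$. For $p>1$, Minkowski's inequality gives
$$\|R^{(j)}(\cdot+iy)\|_{L^p}\le C\mu(\mathbb R)\,y^{-1-j+1/p}.$$
Use Hölder's inequality with $p=2$ and $p=3$. As $y\to0$, we get $I_y\to0$ and $D_y=O(1)$, uniformly on compact subsets of $\mathcal N$.

For the non-atomic part of $\mu$, we have $y^{1+j}\|R^{(j)}(\cdot+iy)\|_\infty\to0$. By interpolation, its $L^p$ bound gains a factor $o(1)$. Atoms of small total mass contribute little, and cross terms between distinct atoms vanish in the limit. For a single atom, $y^3\int\bar aa^3dx=-\pi/4$ and $y^3\int|a|^4dx=\pi/2$. With $n(x)=\mu_F(\{x\})$, we conclude that
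$$D_y(F)\to D_0(F)=-\frac\pi2\int f\Big(n^2+2\kappa n-\frac2\beta\Big)d\mu_F=-\frac\pi2\int f\,(n-1)\Big(n+\frac2\beta\Big)d\mu_F .$$

After stopping, $\int D_0(Z_r)dr$ is a bounded limit of martingales. It is continuous and of finite variation, so it vanishes. Letting $f$ range over a countable dense family, we find that for almost every $t$, $n=1$ holds $\mu_{Z_t}$-almost everywhere. The lemma follows since $\mathcal N_p$ is closed. ∎

## 3. Uniform rigidity

In this section we compare a solution with the deterministic flow. Let $Z$ be a solution on $[s,t]$ with $Z_s$ deterministic. Put
$$G_r=S_{r-s}Z_s,\qquad \Delta_r=Z_r-G_r,\qquad \psi_{r,u}=\omega_{r,u}'\cdot(\Delta_r\circ\omega_{r,u}).$$
For $w\in\mathbb H$ and $y=\operatorname{Im}w$, define $N(w)=y\operatorname{Im}G_t(w)+y^2/(t-s)$.

**Proposition 3.1.** *We have $(t-s)\mathfrak c(Z_s)<1$, so these objects are defined. For all $w\in\mathbb H$ and $L>0$,*
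$$\mathbb P\big(y|\Delta_t(w)|\ge L\big)\le Ce^{-cL^2}. \tag{3.1}$$
*If $L\le N(w)$, then also*
$$\mathbb P\Big(\sup_{s\le r\le t}\ \sup_{B(w,y/2)}y|\psi_{r,t}|\ge L\Big)\le Ce^{-cL^2}. \tag{3.2}$$

*Proof.* Assume for now that $(t-s)\mathfrak c(Z_s)<1$. We may take $L\ge1$.

**Step 1: One characteristic.** Fix $u\in[s,t]$ and $z\in\mathbb H$. Put $z_r=\omega_{r,u}(z)$, $\eta_r=\operatorname{Im}z_r$, and
$$e_r=\big(|\Delta_r|/\eta_r+|\Delta_r'|+\eta_r|\Delta_r''|\big)(z_r).$$
We claim that if $\sigma$ is a stopping time with $\int_s^{\sigma\wedge u}e_r\,dr\le C$, then
$$\mathbb E\exp\Big(c\sup_{r\le\sigma\wedge u}\eta_u^2|\psi_{r,u}(z)|^2\Big)\le C. \tag{3.3}$$

Write $\Lambda=\Lambda_{G_r}(z_r)$, $q=\operatorname{Re}\Lambda$, and $X_r=\eta_r\Delta_r(z_r)-i\kappa$. Since $\dot z_r=-G_r(z_r)$, equation (1.3) gives
$$dX=\eta\,(dM)(z_r)+\big[(\Delta'-\Lambda)X+\kappa(\eta G''-i\Lambda)+\kappa(\eta\Delta''+i\Delta')\big]dr.$$
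By (2.3), the last two terms are $O(q+e)$. The bracket of the martingale part with its conjugate has rate $q_{Z_r}(z_r)/\beta\le(q+e)/\beta$.

Direct differentiation gives $\partial_r\log(\omega'_{r,u}(z)/\eta_r)=\Lambda$. Hence
$$\gamma_r:=\frac{\eta_u|\omega'_{r,u}(z)|}{\eta_r}=\exp\Big(-\int_r^uq\Big)\le1,\qquad \int_s^u\gamma q\le1. \tag{3.4}$$
Set $\Gamma_r=\eta_u\eta_r^{-1}\omega'_{r,u}(z)\exp(-\int_s^r\Delta')$. Then $|\Gamma_r|\asymp\gamma_r$ up to time $\sigma\wedge u$, and
$$d(\Gamma X)=\Gamma\eta\,(dM)(z_r)+O\big(\gamma(q+e)\big)dr.$$
The total drift and the total bracket are bounded by $C$, and $X_s=-i\kappa$. Since $\eta_u|\psi_{r,u}(z)|=\gamma_r|X_r+i\kappa|$, the exponential martingale inequality gives (3.3).

**Step 2: The stopping time.** Suppose $L\le N=N(w)$. Let $w_r=\omega_{r,t}(w)$, $y_r=\operatorname{Im}w_r$, and $h=y_r/y\ge1$. Choose times $t=u_0>u_1>\dots>u_K=s$ such that $q_{G_r}(w_r)$ has integral $1$ over each $[u_{k+1},u_k]$, except that the last integral may be smaller.

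Put $D_k=B(w_{u_k},y_{u_k}/2)$. Let $\sigma$ be the first time $r$ such that, for some $k<K$ with $r\le u_k$,
$$y_{u_k}\sup_{D_k}|\psi_{r,u_k}|\ge(k+1)L.$$
If there is no such time, set $\sigma=\infty$.

Take $r\le\sigma$ with $r\in[u_{k+1},u_k]$. By (3.4) and (2.5), we have $k\le\log(2h)$ and $y_{u_k}|\omega_{r,u_k}'(w_{u_k})|\ge y_r/e$. By Koebe's theorems, $\omega_{r,u_k}(D_k)$ contains $B(w_r,cy_r)$, and $|\omega_{r,u_k}'|\ge cy_r/y_{u_k}$ on $D_k$. Therefore
$$y_r|\Delta_r|\le C(k+1)L\le CNh^{1/2}\quad\text{on }B(w_r,cy_r).$$

On a hyperbolic ball of any fixed radius around $w_r$, Schwarz–Pick applied to $Z_r$ and $G_r$ gives
$$y_r|\Delta_r|\le Cy_r\big(\operatorname{Im}G_t(w)+|\Delta_r(w_r)|\big)\le CNh.$$
The three circles theorem now gives $y_r|\Delta_r|\le CNh^{1-\alpha}$ on any fixed smaller ball, for some constant $\alpha>0$.

Let $z\in D_k':=B(w_{u_k},3y_{u_k}/4)$. By Schwarz–Pick, $\omega_{r,u_k}(z)$ stays within a fixed hyperbolic distance of $w_r$ for all $r\le u_k$. Cauchy's estimates then give, along this characteristic,
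$$\int_s^{\sigma\wedge u_k}e_r\,dr\le\frac{CN}{y^2}\int_s^th^{-1-\alpha}dr\le\frac{CN}{y^2}\min\Big(t-s,\frac y{\operatorname{Im}G_t(w)}\Big)\le C.$$
So (3.3) holds for $u=u_k$ and every $z\in D'_k$.

For holomorphic $f$, the function $\exp(c|f|^2)$ is subharmonic. Its supremum on $D_k$ is therefore at most $C$ times its average on $D_k'$. Hence
$$\mathbb P(\sigma\le t)\le\sum_kCe^{-c(k+1)^2L^2}\le Ce^{-cL^2}.$$
The constraint with $k=0$ gives (3.2).

**Step 3: Conclusion.** It remains to prove (3.1) when $N(w)<L$. Move vertically up to a point $w'$, of height $y'$, with $N(w')=L$. Outside an event of probability $Ce^{-cL^2}$, we have $y'|\Delta_t(w')|\le L$. Then $y'\operatorname{Im}G_t(w')\le L$ and $y'\operatorname{Im}Z_t(w')\le2L$. By (2.2), $y|\Delta_t(w)|\le4L$, as required.

Finally, put $\mathfrak c_0=\mathfrak c(Z_s)$, and suppose $(t-s)\mathfrak c_0\ge1$. For $r<s+1/\mathfrak c_0$, (3.1) and (2.1) give, almost surely,
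$$\operatorname{Im}Z_r(i)\ge\mathfrak c(Z_r)=\mathfrak c(G_r)\ge\frac{\mathfrak c_0}{1-(r-s)\mathfrak c_0}.$$
This contradicts continuity at time $s+1/\mathfrak c_0$. ∎

**Corollary 3.2.** *Let $Z^n$ be solutions on $[s_n,t]\supset[t_0,t]$ with deterministic initial values, and suppose that $G^n_t(i)$ is bounded. Then $Z^n$ is tight in $C([t_0,t],\mathcal N)$, and every limit is a solution.*

*Proof.* Fix $L$, and let $y\ge1$ be the least height with $N(iy)\ge L$. Put $\zeta=G^n_t(iy)$ and $w_r=iy+(t-r)\zeta$. Then $y\operatorname{Im}\zeta$ is bounded uniformly in $n$, and so is $\zeta$, by (2.2).

Outside the event in (3.2), inequality (2.5) gives $|Z^n_r(w_r)-\zeta|\le2L/y$ for all $r$. Thus $\operatorname{Im}w_r\operatorname{Im}Z_r^n(w_r)$ is bounded on $[t_0,t]$. By (2.2), so is $Z_r^n(\operatorname{Re}w_r+i)$. This is compact containment. The coefficients of (1.3) are continuous on $\mathcal N$, so tightness and passage to the limit follow by stopping. ∎

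## 4. Uniqueness from asymptotic expansions

In this section we show that, outside the case of a constant profile, the deterministic flow determines the law.

**Proposition 4.1.** *Let $Z^n$ be solutions on $[t-\tau_n,t]$ with deterministic initial values $F_n$. Suppose that $\tau_n\to\tau_\infty\in(0,\infty]$ and $S_{\tau_n}F_n\to G$. If $\tau_\infty=\infty$, suppose also that $\liminf_{\eta\to\infty}\eta^{-1/3}|G(i\eta)|>0$. Then $Z_t^n$ converges in law, and the limit depends only on $(\tau_\infty,G)$.*

### 4.1. Expansion at one point

Return to the setting of Section 3. Call $w$ *regular* if
$$|G_t'(w)|+\frac1{t-s}\ge\frac{N(w)}{5(\operatorname{Im}w)^2}.$$
Regularity and $N$ are invariant under scaling and translation, so in this subsection we take $w=i$. Write
$$G=G_t,\quad N=N(i),\quad \tau=t-u,\quad \vartheta=(1+\tau N)^{-1},\quad \psi_u=\psi_{u,t}.$$
For a small absolute constant $r\le1/8$, expand $\psi_u(\pm i+r\xi)=\sum_mp_m^\pm(u)\xi^m$.

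Let $0<\varepsilon<1$, $L=\varepsilon N$, and $\rho_m=L(m+1)^{-3/2}$. Give the variable $p_m^\pm$ degree $m+1$. For a polynomial $Q$ in these variables, define $\|Q\|$ by replacing every coefficient by its modulus and every $p_m^\pm$ by $\rho_m$.

**Lemma 4.2.** *Suppose that $i$ is regular and $N\ge\varepsilon^{-2}$. The drift of $Q(p(u))$ is $(\mathcal L_uQ)(p(u))$, where $\mathcal L_u$ is a linear operator on polynomials. It depends only on $(\tau,G)$, continuously, and raises degrees by at most $2$. If $\deg Q\le W\le\varepsilon^2N^{4/5}$, then*
$$\|\mathcal L_uQ\|\le C_0\,\varepsilon W\,N\vartheta^2\,\|Q\|,$$
*where $C_0$ depends only on $\beta$.*

*Proof.* Put $\omega=\omega_{u,t}$, $\chi=\psi_u/\omega'=Z_u\circ\omega-G$, and $K=G[z,z']$. By (1.3), the drift and bracket rates of $\psi_u$ are
$$\partial_z\Big(\frac{\chi^2}2+\frac{\kappa\chi'}{\omega'}\Big)+\frac{\kappa G''}{\omega'^2},\qquad \frac2\beta\,\partial_z\partial_{z'}\frac{K+\chi[z,z']}{1+\tau K}. \tag{4.1}$$

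On products of the discs $B(\pm i,1/2)$, the function $K$ and its derivatives of fixed order are $O(N)$. At the centers, $|K|+1/(t-s)\ge N/5$, because $K(i,-i)=\operatorname{Im}G(i)\ge|G'(i)|$. Take $r$ small. Since $\tau\le t-s$, inequality (2.5) shows that $1/(1+\tau K)$ and $1/\omega'$ are $O(\vartheta)$ on the discs $B(\pm i,3r)$.

Say that a power series in $\xi$ or $(\xi,\xi')$ has *size* $A$ if each coefficient of total order $m$ has norm $O(A(m+1)^{-3/2})$. Three rules follow by convolving coefficients.

- Sizes multiply for series in one variable.
- Multiplication by a deterministic holomorphic function, bounded by $A'$ on the polydisc of radius $2$, multiplies the size by $A'$.
- Taking a divided difference preserves size. When $z,z'$ are in opposite half planes, this is multiplication by the bounded function $1/(z-z')$.

Thus $\chi$ has size $L\vartheta$, $\chi^2$ has size $L^2\vartheta^2$, and $\chi[z,z']/(1+\tau K)$ has size $L\vartheta^2$. The deterministic terms in (4.1) have size $N\vartheta^2$, because $\partial_z\frac K{1+\tau K}=\frac{\partial_zK}{(1+\tau K)^2}$.

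Let $b_m$ be the drift of $p_m^\pm$, and $c_{ml}$ the bracket rate of $p_m^\pm$ and $p_l^\pm$, for any signs. These are polynomials of degrees at most $m+3$ and $m+l+4$, and
$$\|b_m\|\le C\vartheta^2\big[(m+1)L+(m+1)^2+N/L\big]\rho_m,\qquad \|c_{ml}\|\le\frac{CN\vartheta^2(m+1)(l+1)}{(m+l+1)^{3/2}}.$$
Apply Itô's formula to a monomial, and sum over its factors and pairs of factors. Using $\frac{(m+1)(l+1)}{m+l+1}\le W$, we obtain
$$\|\mathcal L_uQ\|\le C\vartheta^2\Big[LW+W^2+\frac{NW}L+\frac{NW^{7/2}}{L^2}\Big]\|Q\|.$$
Each term in the bracket is at most $\varepsilon NW$. ∎

Fix $\varepsilon$ with $3C_0\varepsilon\le1/10$. Let $\sigma$ be the first time that $\sup_{B(i,1/2)}|\psi_u|$ reaches $L$. By (3.2),
$$\mathfrak p:=\mathbb P(\sigma\le t)\le Ce^{-cN^2}.$$
Up to time $\sigma$, Cauchy's estimates give $|p_m^\pm|\le L4^{-m}\le\rho_m$. So $E_u(Q):=\mathbb E\,Q(p(u\wedge\sigma))$ satisfies $|E_u(Q)|\le\|Q\|$, and
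$$\Big|E_u(Q)-Q(0)-\int_s^uE_{u'}(\mathcal L_{u'}Q)\,du'\Big|\le\mathfrak p\int_s^u\|\mathcal L_{u'}Q\|\,du'.$$

Let $J$ be an integer with $\deg Q\le J\le\varepsilon^2N^{4/5}/3$. Iterate this inequality $J$ times. All degrees are at most $3J$, and $\int_s^tN\vartheta^2du\le1$. Therefore
$$\Big|E_t(Q)-\sum_{j<J}\int_{s<u_j<\dots<u_1<t}(\mathcal L_{u_j}\cdots\mathcal L_{u_1}Q)(0)\Big|\le\Big(\frac{(J/10)^J}{J!}+\mathfrak p\,e^{J/10}\Big)\|Q\|\le Ce^{-J}\|Q\|. \tag{4.2}$$
We also record what Itô's formula gives for $Q=p_0^+p_0^-$. For large $N$, with $C_N$ locally bounded in $N$,
$$\mathbb P(|\psi_u(i)|>\delta)\le\mathfrak p+\frac{C_N}{\delta^2(t-u)}. \tag{4.3}$$

### 4.2. Proof of Proposition 4.1

We first choose the scales. Put $N=\eta\operatorname{Im}G(i\eta)+\eta^2/\tau_\infty$. We claim that along a sequence $\eta\to\infty$,
$$|G'(i\eta)|+1/\tau_\infty\ge N/(4\eta^2),\qquad N\ge c\eta^{4/3}. \tag{4.4}$$
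If $\tau_\infty<\infty$, this holds for all large $\eta$, since $G'(i\eta)$ and $\operatorname{Im}G(i\eta)/\eta$ both tend to $\mathfrak c(G)$.

If $\tau_\infty=\infty$, then $\eta|G'(i\eta)|\ge|G(i\eta)|/4$ for arbitrarily large $\eta$. Otherwise we would have $|G(i\eta)|=O(\eta^{1/4})$. For these $\eta$, (2.1) gives $\operatorname{Im}G(i\eta)\ge|G(i\eta)|/4\ge c\eta^{1/3}$. This proves (4.4). In particular, each such $i\eta$ is regular for $Z^n$ when $n$ is large.

By (3.1), the $Z^n_t$ are tight and their moments converge along weakly convergent subsequences. Let $\hat Z$ and $\check Z$ be two subsequential limits. Define
$$g(z_1,\dots,z_k)=\mathbb E\prod_j(\hat Z-G)(z_j)-\mathbb E\prod_j(\check Z-G)(z_j).$$
This function is holomorphic on $(\mathbb C\setminus\mathbb R)^k$, and $|g|\le C_k\prod_j|\operatorname{Im}z_j|^{-1}$.

Fix a large $\eta$ as in (4.4) and rescale $i\eta$ to $i$. Take $J=\lfloor\varepsilon^2N^{4/5}/4\rfloor$ and $|\xi_j|\le1/2$, and apply (4.2) to
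$$Q=\prod_{j=1}^k\ \sum_{m+1\le J/k}p_m^\pm\xi_j^m,\qquad \|Q\|\le(2L)^k.$$
Since $\psi_t=\Delta_t$, the number $E_t(Q)$ approximates $\mathbb E\prod_j\Delta_t(\pm i+r\xi_j)$. By (3.1) and Cauchy–Schwarz, the error is at most $C_kL^k(2^{-J/k}+\mathfrak p^{1/2})$.

As $n\to\infty$, the finite sum in (4.2) converges along the full sequence. This is dominated convergence, with the integrable bound from Lemma 4.2. Hence
$$|g|\le C_ke^{-c_kN^{4/5}}\le C_k\exp(-c_k\eta^{16/15})\quad\text{on products of the discs }B(\pm i\eta,r\eta/2).$$

Now fix $z_1,\dots,z_k$. Put $f(\xi)=g(z_1\pm i\xi,\dots,z_k\pm i\xi)$, with signs those of $\operatorname{Im}z_j$. This function is bounded and holomorphic on $\{\operatorname{Re}\xi>0\}$, and we normalize it so that $|f|\le1$. For large $\eta$ in our sequence, $-\log|f|\ge c\eta^{16/15}$ on $B(\eta,r\eta/4)$. Outside this disc, the maximum principle gives
$$-\log|f(\xi)|\ge c\,\eta^{16/15}\log\Big|\frac{\xi+\eta}{\xi-\eta}\Big|.$$
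For fixed $\xi$, the right side is of order $\eta^{1/15}$, which tends to infinity. Thus $f\equiv0$ and $g\equiv0$.

By (3.1), the moments determine the law. So $\hat Z$ and $\check Z$ have the same law. Interleaving two sequences shows that the limit depends only on $(\tau_\infty,G)$. ∎

### 4.3. Proof of Theorem 1.4

The conditions on $F$ are necessary by Lemma 2.2 and Proposition 3.1. For existence, approximate $F$ by finite sums, run DBM, and apply Corollary 3.2.

Proposition 4.1 shows that every deterministic initial value determines the one-time marginals. The standard conditioning argument [EK, Theorem 4.4.2] then gives uniqueness in law and the Markov property. Continuity in $F$ follows from uniqueness and Corollary 3.2. ∎

## 5. Coupling for constant profiles

In this section we treat the case excluded from Proposition 4.1.

**Proposition 5.1.** *Let $v\in\mathbb H\cup\mathbb R$. There is at most one law of a solution on $\mathbb R$ such that*
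$$\mathbb P\big(\operatorname{Im}w\,|Z_t(w)-v|\ge L\big)\le Ce^{-cL^2}\quad\text{for all }t\in\mathbb R,\ w\in\mathbb H,\ L>0. \tag{5.1}$$

*Proof.* By (2.4), we may assume that $v=0$ or $v=i$.

If $v=0$, then (5.1) shows that $Z_t$ is a finite sum $\sum_{j\le n}(x_j-w)^{-1}$. By Theorem 1.4, it evolves by DBM. Given the past at time $-S$, the sum $\sum_jx_j(0)$ is Gaussian with variance $2nS/\beta$. Letting $S\to\infty$ forces $n=0$.

Now let $v=i$, and let $Z,\tilde Z$ be independent solutions satisfying (5.1). For $t\le0$, put $y=y_t=1-t$ and
$$e_t=\frac{|Z_t(iy)-i|}y+|Z_t(iy)-i|^2+|Z_t'(iy)|+\frac1{y^2},\qquad \Xi=\int_{-\infty}^0y^{1/2}e_t\,dt.$$
By (5.1), $\mathbb Ee_t\le Cy^{-2}$, so $\mathbb E\,\Xi<\infty$. Note also that $q_{Z_t}(iy)=1/y+O(e_t)$.

**Step 1: Particle locations.** Write $\mu=\mu_{Z_t}$. By (5.1), the mass of a unit interval has uniformly bounded moments of every order. For $x\ge1$, a direct estimate of the Poisson kernel gives
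$$\Big|\mu((0,x])-\frac1\pi\int_0^x\operatorname{Im}Z_t(u+i)\,du\Big|\le C\int\frac{x\,d\mu(a)}{(1+|a|)(1+|a-x|)}.$$
The right side has $L^p$ norm at most $C_p\log(2+x)$. So does $\int_0^x(Z_t(u+i)-i)\,du$, as one sees by moving the contour to height $x$. The same argument applies to negative $x$.

Put $\epsilon=1/20$, and label the poles increasingly from the origin. By Borel–Cantelli, almost surely, for all large integers $S$ the poles of $Z_{-S}$ satisfy
$$|x_j-\pi j|\le C(S+|j|)^\epsilon,\qquad j\in\mathbb Z. \tag{5.2}$$
It follows that $Z_{-S}(w)=\lim_n\sum_{|j|\le n}(x_j-w)^{-1}$. Indeed, both sides have the same measure and tend to $i$ at $i\infty$. The same holds for $\tilde Z$.

**Step 2: Matching the phases.** For $F\in\mathcal N_p$, define $\varphi(F,y)\in\mathbb R/\pi\mathbb Z$ by
$$e^{2i\varphi}=\exp\Big(-\int_{-iy}^{iy}F(z)\,dz\Big),$$
along any path avoiding the poles. Since the residues are integers, $\varphi$ is well defined and continuous in $(F,y)$.

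For a finite DBM, write
$$a_j=(x_j-iy)^{-1},\qquad \theta_j=\arg(x_j-iy),\qquad p_j=\frac{\partial\theta_j}{\partial x_j}=y|a_j|^2.$$
Then $\varphi=\sum_j\theta_j$. With $y=y_t$, we have $d\theta_j=\sqrt{2/\beta}\,p_j\,dB_j+D_j\,dt$, where
$$D_j=\operatorname{Im}\Big[a_j\Big(i+\sum_{k\ne j}\frac1{x_j-x_k}\Big)-\frac{a_j^2}\beta\Big].$$
Summing over $j$, a continuous lift of $\varphi(Z_t,y_t)$ has drift $-\operatorname{Im}[\frac12(Z_t-i)^2+\kappa Z_t'](iy)$ and bracket rate $q_{Z_t}(iy)/\beta$. These expressions are continuous in $Z_t$. By Theorem 1.4 and finite approximation, they are valid for every solution.

By independence, the phase difference of $Z$ and $\tilde Z$ has drift $O(e+\tilde e)$ and bracket rate $2/(\beta y)+O(e+\tilde e)$. Fix $K>1$ and let $S\to\infty$. The increments of the phase difference on $[-KS,-S]$ converge, after rescaling time, to those of a Brownian motion run for time $(2/\beta)\log K$. Its range exceeds $\pi$ with probability tending to one as $K\to\infty$.

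Hence, almost surely, there is a sequence of integers $S\to\infty$ along which the phase difference at time $-S$ tends to $0$ in $\mathbb R/\pi\mathbb Z$.

**Step 3: The coupling.** Let $\mathcal F_t$ be the natural filtration of $Z$. Fix a realization for which Steps 1 and 2 hold. By backward martingale convergence, we may also assume the following:

- $\mathbb E[\Xi\mid\mathcal F_{-S}]$ is bounded in $S$;
- the conditional laws of $Z_0$ and $\tilde Z_0$, each given its own past at time $-S$, converge as $S\to\infty$.

We will show that the two limits agree. Taking expectations then identifies the laws at time $0$. The same argument works at every time, and Theorem 1.4 finishes the proof.

For two labeled configurations, put
$$A=\sum_j|\theta_j-\tilde\theta_j|,\qquad m=\sum_j(\theta_j-\tilde\theta_j).$$
At time $-S$, (5.2) gives $A\le CS^\epsilon$. The number $m$ equals the phase difference modulo $\pi$, and shifting the labels of $\tilde x$ by one changes $m$ by $\pi$. So, along the sequence from Step 2, a shift of $O(S^\epsilon)$ labels gives $m=o(1)$ while keeping $A\le CS^\epsilon$.

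Truncate both configurations to $|j|\le n(S)$, and run the two finite DBMs from time $-S$ with the same Brownian motions. By the continuity in Theorem 1.4, we can take $n(S)$ so large that:

- their laws at time $0$ are within $o(1)$ of the two conditional laws;
- initially $m=o(1)$;
- the variables $\int_{-S}^0y^{1/2}e_t\,dt$, now computed for the first finite system, are tight in $S$.

At time $0$ we have $|Z_0(z)-\tilde Z_0(z)|\le C_zA$. It therefore suffices to show that $A_0\to0$ in probability.

**Step 4: Contraction.** Each $x_j-\tilde x_j$ is absolutely continuous, and $\theta_j-\tilde\theta_j$ is this difference times a positive smooth function. Hence $dA=\sum_js_j\,d(\theta_j-\tilde\theta_j)$ with $s_j=\operatorname{sgn}(\theta_j-\tilde\theta_j)$, and there is no local time term.

At almost every time, both configurations are strictly ordered. Interpolate between them linearly in the angles. The tangent vector $u$ in the $x$ variables satisfies $p_ju_j=\theta_j-\tilde\theta_j$. For any numbers $s_j$, the identity $a_k-a_j=(x_j-x_k)a_ja_k$ gives
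$$\sum_js_j\,\partial_uD_j=\sum_js_ju_j\operatorname{Im}\Big[a_j^2\Big(\sum_ka_k-i\Big)+2\kappa a_j^3\Big]+\sum_{j\ne k}\frac{p_k(s_k-s_j)u_j}{(x_j-x_k)^2}. \tag{5.3}$$

Since $|da_j/d\theta_j|=1/y$, along the interpolation we have
$$\sum_ka_k=Z_t(iy)+O(A/y),\qquad \sum_kp_k^2=\frac1{2y}+O(e+A/y^2).$$
So for $|s_j|\le1$, the first sum on the right of (5.3) is $O((e+A/y^2)A)$.

If all $s_j=1$, the second sum vanishes. If the $s_j$ are the signs, all its terms are nonpositive. In that case we use $|a_j-a_k|\le1/y$, which gives $(x_j-x_k)^{-2}\ge p_jp_k$. The second sum is then at most
$$-\sum_{j,k}p_k^2\,p_j(|u_j|-s_ku_j)=-\sum_kp_k^2\,(A-s_km)\le-(A-|m|)\sum_kp_k^2 .$$
We conclude that
$$dA\le-\frac{A-|m|}{2y}\,dt+C\Big(e+\frac A{y^2}\Big)A\,dt+dR,\qquad dm=O\Big(\Big(e+\frac A{y^2}\Big)A\Big)dt+dR'. \tag{5.4}$$
Here $R$ and $R'$ are martingales. Their bracket rates are at most $CA^2/y^2$, because $|p_j-\tilde p_j|\le|\theta_j-\tilde\theta_j|/y$.

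On $[-S,-\sqrt S]$, stop when $A$ reaches $S^{2\epsilon}$. On this interval, $\int e=O(S^{-1/4})$ in probability and $\int y^{-2}\le S^{-1/2}$. So the integrated error terms and the martingales in (5.4) are uniformly $o(1)$ in probability. Hence $\sup|m|=o(1)$, and with probability tending to one the stopping does not occur. Grönwall's inequality gives
$$A_{-\sqrt S}\le CS^{\epsilon-1/4}+o(1)=o(1).$$

On $[-\sqrt S,0]$, stop when $A$ reaches $1$. Then $A\exp(-C\int e)$ is a nonnegative supermartingale, since $|m|\le A$ and $A/y^2\le e$. As $\int e$ is tight, $A_0\to0$ in probability. ∎

## 6. Convergence and classification

### 6.1. Proof of Theorem 1.5

By Lemma 2.1(a) and Corollary 3.2, the $Z^n$ are eventually defined and tight on every compact time interval. Their limits are solutions on $\mathbb R$, and they satisfy (3.1) with $\Delta_t=Z_t-G_t$.

If $G\equiv v$, Proposition 5.1 determines the limit. We call it $\mathbf P_v$.

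If $G$ is nonconstant, then (2.6) and Proposition 4.1 show that every one-time marginal is determined by $\Phi$. By Theorem 1.4, so is the whole law. We call it $\mathbf P_\Phi$. ∎

### 6.2. Proof of Theorem 1.3, apart from item 3

**Existence.** Every $\Phi\in\mathcal D$ occurs, by Lemma 2.1(c). For real $v$, take $Z\equiv v$.

For $v=i$, take $F_n(w)=-n/w$ and $T_n=n$. Then $\zeta=S_{T_n}F_n(w)$ solves $\zeta(w+n\zeta)=-n$, so $\zeta\to i$. At time $0$ the particles form a Gaussian $\beta$-ensemble, whose bulk limit is Sine$_\beta$ [VV]. The other $v\in\mathbb H$ are obtained from (2.4). Stationarity of $\mathbf P_v$ follows from Proposition 5.1.

A diagonal argument with Theorem 1.5 shows that $d\mapsto\mathbf P_d$ is continuous on each of the two index sets. So mixtures are defined, and they are solutions.

**Recovering the datum.** By (3.1) and (2.6), as $y\to\infty$, $Z_0(iy)$ tends in probability to $v$ under $\mathbf P_v$ and to $\infty$ under $\mathbf P_\Phi$.

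Consider $\mathbf P_\Phi$, and put $\Phi_T(z)=T(Z_{-T}(Tz)-z)$. Fix $\zeta\in\mathbb H$ and let $w=H_t(\zeta)$. As $t\to-\infty$, both $G_t'(w)$ and $\operatorname{Im}G_t(w)/\operatorname{Im}w$ are asymptotic to $1/|t|$. So for fixed very negative $t$, the point $w$ is regular for the approximating solutions with large $n$, and $N\asymp|t|$.

Pass to the limit in (4.3), rescaled to $w$. It then applies to
$$\psi_{u,t}(w)=\big(1+(t-u)G_t'(w)\big)\big(Z_u(H_u(\zeta))-\zeta\big).$$
Let $u=-T\to-\infty$, and then let $t\to-\infty$, so that $\mathfrak p\to0$. We obtain
$$\Phi_T\big(\zeta-\Phi(\zeta)/T\big)-\Phi(\zeta)=T\big(Z_{-T}(H_{-T}(\zeta))-\zeta\big)\to0$$
in probability. By $(*)$, $\Phi_T\to\Phi$ locally uniformly in probability.

Thus $d$ is a measurable function of $\mathbf P_d$, and under any mixture it is almost surely a function of the path. In particular, $\nu$ is unique.

**Every solution is a mixture.** Let $Z$ be a solution on $\mathbb R$. By Theorem 1.4, almost surely $Z_t\in\mathcal N_p$ and $\mathfrak c(Z_t)=0$ at all integer times. Given $\mathcal F_{-n}$, the future is the solution started from $Z_{-n}$. By backward martingale convergence, these conditional laws converge almost surely, on every compact time interval, to the conditional law given $\mathcal F_{-\infty}=\bigcap_n\mathcal F_{-n}$.

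Fix such a realization. The conditional laws of $Z_0(i)$ are tight, so (3.1) shows that $S_nZ_{-n}(i)$ is bounded. Let $G$ be a subsequential limit of $S_nZ_{-n}$. By (3.1) again, $\mathfrak c(G)=\mathfrak c(Z_0)=0$ under the limiting law.

By Theorem 1.5, the conditional law given $\mathcal F_{-\infty}$ is some $\mathbf P_d$. Taking expectations expresses the law of $Z$ as a mixture. ∎

## 7. Characterization of the Airy$_\beta$ line ensemble

In this section $Y$ solves (1.1) on $\mathbb R$, and $\nu$ is the mixing measure of the associated $Z$. We write $\Psi(z)=\Phi(z)+z^2$. After passing to subsequences, the limits in (T) and (N) are almost sure. Each condition therefore passes to $\mathbf P_d$ for $\nu$-almost every $d$.

### 7.1. Proof of Theorem 1.2 and Theorem 1.3(3)

**Step 1: Condition (T) makes $\Phi$ quadratic.** Under $\mathbf P_v$ we have $x_1(t)=\pm\infty$, so (T) excludes constant data.

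Suppose (T) holds under $\mathbf P_\Phi$, and let $T=-t_j$. The poles of $\Phi_T$ are at most $(x_1(-T)-T^2/4)/T$, which tends to $-\infty$. So $\Phi$ has no poles. By the definition of $\mathcal D$, it is a real polynomial of degree $k\in\{2,3\}$. Its leading coefficient $\ell$ is positive if $k=3$.

Take a time $t$ at which $x_1(t)<\infty$ with positive probability. By (2.6), along a sequence $R\to\infty$, the functions $R^{-1/k}G_t(Rz)$ converge to some $g\in\mathcal N$ with $\ell g(z)^k=-z$. By (3.1), $R^{-1/k}Z_t(Rz)\to g(z)$ in probability.

Hence $\mu_g((0,\infty))=0$, so $g$ is real and nondecreasing on $(0,\infty)$. This rules out $k=3$ and forces $\ell<0$.

**Step 2: The effect of (N).** Condition (N) also excludes constant data. Suppose it holds under $\mathbf P_\Phi$. By (3.1), the points $\zeta_k=G_t(iy_k-t^2/4)$ satisfy $\zeta_k=\sqrt{iy_k}+t/2+o(y_k^{-1/2})$. By (2.6),
$$\Psi(\zeta_k)=(\zeta_k-t/2)^2-iy_k\to0. \tag{7.1}$$
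If (T) also holds, then $\Psi$ is a polynomial, so $\Psi=0$.

The process $Y^{\rm Ai}$ satisfies (T) by stationarity and (N) by (1.2). This proves Theorem 1.3(3) and Theorem 1.2(2).

**Step 3: Affine shifts.** By Theorem 1.3(1), the maps (2.4) send $\Phi$ to $\gamma^{-1}\Phi(z/\gamma)$ and to $\Phi(z+\alpha)-\delta$. So every real quadratic with $\ell<0$ is obtained from $-z^2$ by these maps. The corresponding solution has
$$\frac{x_1(t)}{t^2}\to\frac14-\frac1{4|\ell|}$$
in probability. Thus (T) forces $\ell=-1$. Mixing over $(\alpha,\delta)$ gives the form in Theorem 1.2(1). The converse is immediate.

**Step 4: Stationary solutions.** In terms of $Y$, Theorem 1.3 says that
$$\Psi(z)=\lim_{t\to-\infty}|t|\Big(Y_t\big((z-t/2)^2\big)-(z-t/2)\Big),\qquad\text{or}\qquad v=\lim_{y\to\infty}Y_t(iy)+\frac t2 .$$
So the time shift $Y\mapsto Y_{\cdot+h}$ acts by $\Psi\mapsto\Psi(\cdot+h/2)$ and $v\mapsto v-h/2$. No nonzero finite measure is invariant under the second action. By uniqueness of $\nu$, the solution $Y$ is stationary exactly when $\nu$ is carried by $\mathcal D$ and the law of $\Psi$ is translation invariant.

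We claim that then $\Psi\in\mathcal N_p$ almost surely. For $F\in\mathcal N$,
$$F[z,\bar z]+F[z',\bar z']-2\operatorname{Re}F[z,\bar z']=\int\Big|\frac1{x-z}-\frac1{x-z'}\Big|^2d\mu_F\ge0.$$
The left side vanishes on real quadratics and passes to limits. So the inequality holds for $\Psi$.

Fix $z$. By Poincaré recurrence, almost surely there are real $h_n\to\infty$ with $\Psi(z+h_n)\to\Psi(z)$. Take $z'=z+h_n$. The cross term tends to zero, which gives $\operatorname{Im}\Psi(z)\ge0$ and proves the claim.

Conversely, if $\Psi\in\mathcal N_p$, then $\Psi(z)-z^2\in\mathcal D$, as one sees along the ray $z=x(1+i)$, $x\to\infty$. This gives the bijection.

Finally, suppose that $Y$ is stationary and $x_1(0)<\infty$. Under $\mathbf P_\Phi$, the function $Z_0$ is nonconstant and $\mathfrak c(Z_0)=0$, so $x_1(0)>-\infty$. Hence $x_1(t)$ is tight and (T) holds. Tightness also forces $\alpha=0$. ∎

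### 7.2. Proof of Corollary 1.6

**Step 1: Moments.** This step follows [BMP, BH]. Put $y=\operatorname{Im}w$ and $U=s(w)^2-V(w)$, and take $Q=U^{p-1}\bar U^p$ in (1.5). We have $|s'(w)|\le|s(w)|/y$, and $|\partial_{w'}s[w,w']|\le|s(w)|/y^2$ for $w'\in\{w,\bar w\}$. Therefore
$$\mathbb E|U|^{2p}\le\frac Cy\,\mathbb E|s||U|^{2p-1}+\frac{Cp}{y^2}\,\mathbb E|s|^2|U|^{2p-2}.$$
Using Hölder's inequality and $|s|^2\le|U|+|V|$, we get
$$\|U\|_{2p}\le\frac{Cp}{y^2}+\frac{C\sqrt{p|V(w)|}}y .$$
So $s(w)$ has Gaussian tails, and $s(iy)^2-V(iy)\to0$ in probability as $y\to\infty$.

**Step 2: A stationary solution.** Let $\mathcal L$ be the generator of (1.1) if $V(w)=w$, and of (1.3) if $V=-1$. In (1.5), replace $Q$ by $\partial_lQ$, apply $\frac12\partial_w$, set $w=w_l$, and sum over $l$. This gives $\mathbb E[\mathcal LQ(s)]=0$.

By the Gaussian tails, this identity extends to imaginary exponentials. By Fourier inversion, it extends to the functions $f(s(i),s(w_1),\dots,s(w_k))$ with $f\in C_c^\infty$.

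These functions form a dense algebra in $C_0(\mathcal N_p)$, and $\mathcal N_p$ is locally compact and separable. The operator $\mathcal L$ maps them into $C_0(\mathcal N_p)$. It satisfies the positive maximum principle, because a solution starts from every point. Under these hypotheses, Echeverría's theorem [EK, Theorem 4.9.17] gives a stationary solution $X_t$ of the martingale problem whose marginal is the law of $s$.

The marginal has all moments, so removing the cutoffs extends the martingale property to polynomials. For $m(h)=\mathbb E|X_h(w)-X_0(w)|^4$, that property and Cauchy–Schwarz give $m(h)\le C\int_0^h\sqrt m$. Hence $m(h)\le Ch^2$, and $X$ has a continuous version. Extending it by stationarity gives a solution on $\mathbb R$ in the sense of Definition 1.1.

**Step 3: Identification.** Suppose $V=-1$. A time shift of $Z$ sends $\Phi(z)$ to $\Phi(z)+hz$. This action has no nonzero finite invariant measure, so the datum is almost surely a constant $v$. Step 1 gives $v^2=-1$, so $v=i$.

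Suppose $V(w)=w$. Since $|s(iy)+\sqrt{iy}|\ge\sqrt{y/2}$, Step 1 gives (N). By Section 7.1, $\Psi\in\mathcal N_p$ has a translation invariant law and satisfies (7.1). As $\arg\zeta_k\to\pi/4$,
$$\operatorname{Im}\Psi(\zeta_k)\ge c\,\frac{\mu_\Psi([-|\zeta_k|,|\zeta_k|])}{|\zeta_k|}.$$
By the ergodic theorem, a translation invariant configuration is almost surely either empty or of positive lower density. So $\mu_\Psi=0$. Then $\Psi$ is affine, and (7.1) gives $\Psi=0$. Hence $s$ has the law of $Y_0^{\rm Ai}$. ∎
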